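# Capillary Waves and the Interface of the 3-dimensional Φ⁴ Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the interface between the two phases of the continuum $\Phi^4_3$ model is rough, for every coupling constant and every mass. Under Dobrushin boundary conditions at distance $L$, the magnetization at height $x_3$ is $O((1+|x_3|)/\sqrt{\log L})$. The interface therefore has width at least of order $\sqrt{\log L}$, as predicted by capillary wave theory, in contrast with the rigid interface of the Ising model on $\mathbb Z^3$.

## 1 Introduction

This work concerns the equilibrium states of the stochastic quantization equation

$$\partial_tu=\Delta u-\lambda u^3-(r-\infty)u+k+\sqrt2\,\xi,\qquad x\in\mathbb R^3,\tag{1.1}$$

where $\xi$ is a space-time white noise, $\lambda>0$, $r\in\mathbb R$, and $k$ is an external field. Formally, the equilibrium state is the $\Phi^4_3$ measure

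$$\exp\Big(-\int\tfrac12|\nabla\phi|^2+\tfrac\lambda4\phi^4+\tfrac{r-\infty}2\phi^2-k\phi\Big)\,d\phi .$$

For $r$ negative enough it has two phases of opposite magnetization [FSS, CGW]. We ask whether these phases can coexist on the two sides of a plane.

Let us first fix the model. Write $\mathcal B$ for the bounded measurable functions with compact support, and call *field* a function $k=c+h$ with $c\in\mathbb R$ and $h\in\mathcal B$. Take $M\ge r$ so large that the $\Phi^4_3$ measure $\nu$ of mass parameter $M$ is weakly coupled. We use weak coupling boundary conditions, in the spirit of [FO]:

$$\langle F\rangle_k=\lim_{\Lambda\uparrow\mathbb R^3}\frac1{Z_\Lambda}\int F\,\exp\Big(\frac{M-r}2\int_\Lambda{:}\phi^2{:}+\phi(k1_\Lambda)\Big)\,d\nu .\tag{1.2}$$

The magnetization is $m_k(x)=\langle\phi(x)\rangle_k$, and $B_L$ is the ball of radius $L$ centred at $0$.

We say that $h\in\mathcal B$ is a *Dobrushin field of range $L$ and strength $H$* if it is odd in $x_3$, if $0\le h\le H$ on $\{x_3>0\}$, and if $|h|\le1/L$ on $B_L$. This covers opposite boundary conditions imposed outside $B_L$. It also covers a weak "gravity" $L^{-1}\operatorname{sgn}x_3$ acting in an arbitrarily large volume.

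**Theorem 1.1.** *Let $\lambda>0$, $r\in\mathbb R$ and $H\ge1$. There is a constant $C$ such that, for every $L\ge2$ and every Dobrushin field $h$ of range $L$ and strength $H$,*

$$|m_h(x)|\le C\,\frac{1+|x_3|}{\sqrt{\log L}}\qquad\text{for almost every }x\in B_{L/2}.\tag{1.3}$$

In particular, the profile cannot reach a fixed fraction of the spontaneous magnetization below a height of order $\sqrt{\log L}$.

The main difficulty is that (1.3) is false on the lattice. At low temperature the Ising model on $\mathbb Z^3$ has a rigid interface [Do, vB], so a proof must use the continuous symmetry of space. The natural attempt is a Mermin–Wagner deformation. It fails because it deforms the two bulk phases along with the interface, at a cost proportional to the volume. We will instead bound the stiffness of the interface by comparing two motions of a large spherical droplet, dilation and translation. The bulk contributions cancel in this comparison.

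Equation (1.1) was solved locally in time by Hairer [Ha] and by Catellier and Chouk [CC], and globally by Mourrat and Weber [MW]. Its invariant measures on $\mathbb R^3$ were constructed in [GH]. Uniqueness is known at weak coupling [DHYZ], and on $\mathbb R^2$ throughout the high temperature phase [BDW]. At low temperature, [CGW] proves surface order large deviations, which do not decide whether an interface is rigid.

The width $\sqrt{\log L}$ is the prediction of capillary wave theory [BLS]; see [JR] for a perturbative computation in $\Phi^4_3$. Roughness has been proved for effective models, in which the interface is by definition a height function [BLL, FS]; see [BEF] for a survey. The planar Ising model has no interface states [Ai, Hi]. We know of no earlier proof of roughness for a three-dimensional ferromagnet at positive temperature.

Two identities from the theory of liquids lie behind our argument: the translation identity of Lovett–Mou–Buff and Wertheim [LMB, We], and the second moment formula for the surface tension of Triezenberg and Zwanzig [TZ]. We prove averaged versions of them on a sphere, where no limits need to be exchanged.

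The proof has two steps. The first uses only a short list of properties, collected in Definition 2.1 under the name of *ferromagnetic family*.

**Theorem 1.2.** *Every ferromagnetic family satisfies (1.3).*

The second step contains the renormalization.

**Theorem 1.3.** *For every $\lambda>0$ and $r\in\mathbb R$, the limits (1.2) exist and form a ferromagnetic family.*

Theorem 1.1 follows from these two results. The conclusion extends from the magnetization to the law of the field.

**Corollary 1.4.** *Let $h_n$ be Dobrushin fields of fixed strength whose ranges tend to infinity. Every limit point of $\langle\cdot\rangle_{h_n}$ is invariant under $\phi\mapsto-\phi$ and under the reflection $x_3\mapsto-x_3$.*

**Remark 1.5.** We treat boundary fields that are odd across a plane. We do not classify the states produced by arbitrary boundary conditions, we do not identify the limit points in Corollary 1.4, and we prove no upper bound on the width.

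**Plan of the paper.** Section 2 introduces ferromagnetic families and droplets. Section 3 proves Theorem 1.2 and Corollary 1.4. Section 4 proves Theorem 1.3. The appendix derives the correlation inequalities that we need in a less familiar form.

## 2 Ferromagnetic families

### 2.1 Definition

A state is the law of a linear process $(\phi(f))_{f\in\mathcal B}$ with finite exponential moments. We write $G_k(f,g)$ for the covariance of $\phi(f)$ and $\phi(g)$ under $\langle\cdot\rangle_k$.

**Definition 2.1.** A *ferromagnetic family* is a collection of states $\langle\cdot\rangle_k$, indexed by fields, such that
$$\langle F\rangle_{k+h}=\langle Fe^{\phi(h)}\rangle_k/\langle e^{\phi(h)}\rangle_k\qquad(h\in\mathcal B),$$
and which has the following properties.

**(F1) Symmetry.** The family is covariant under Euclidean isometries and under $(\phi,k)\mapsto(-\phi,-k)$.

**(F2) Boundedness.** For every $H$ there is $\bar m$ such that $\langle\phi(f)\rangle_k=\int fm_k$ with $|m_k|\le\bar m$, whenever $|k|\le H$.

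**(F3) Monotonicity.** If $k\le k'$ then $m_k\le m_{k'}$.

**(F4) Reflections.** Let $\mathbb H$ be a half-space and $\theta$ the reflection in its boundary.

- (a) If $k\ge k\circ\theta$ on $\mathbb H$, then $m_k\ge m_k\circ\theta$ on $\mathbb H$. Moreover, if $F$ is 1-Lipschitz in each variable,
$$\big|\langle F((\phi(f_i))_i)\rangle_k-\langle F((\phi(f_i\circ\theta))_i)\rangle_k\big|\le\sum_i\int_{\mathbb H}(|f_i|+|f_i\circ\theta|)(m_k-m_k\circ\theta).$$
- (b) If $k,k'$ are odd under $\theta$ and $0\le k\le k'$ on $\mathbb H$, then $m_k\le m_{k'}$ on $\mathbb H$.
- (c) If $k=k\circ\theta$ and $f$ vanishes outside $\mathbb H$, then $G_k(f,f\circ\theta)\ge0$.

**(F5) Finite surface tension.** For every $H$ there is $C$ such that, for $0\le k\le H$ and $R\ge1$,
$$\big|\log\langle e^{-2\phi(k1_{B_R})}\rangle_k\big|\le CR^2 .$$

By (F3), $G_k$ is a nonnegative Radon measure on $\mathbb R^3\times\mathbb R^3$. Integrating (F2) along $k+tf$ gives

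$$\langle e^{\phi(f)}\rangle_k\le e^{\bar m\|f\|_1}\qquad\text{if }|k|+|f|\le H.\tag{2.1}$$

Hence $G_k(f,f)$ is uniformly bounded when $k$ is bounded, $|f|\le1$, and $f$ is supported in a unit ball. The same estimate justifies differentiation with respect to smooth families of compactly supported fields.

In Sections 2 and 3, constants depend only on the family and on $H$.

### 2.2 Description of the strategy

We hold a flat interface in place by a field of size $\varepsilon$. Let $a$ be the slope of the resulting profile, and let $\Gamma$ be the horizontal covariance of the field near the interface.

Translation invariance shows that $\Gamma$ has total mass $a/\varepsilon$. The essential estimate is that its second moment is $O(\varepsilon^{-2})$. Reflection positivity turns these two facts into
$$\widehat\Gamma(q)\ge\frac{a^2}{\varepsilon a+\kappa|q|^2}.$$
Integrating over $q\in\mathbb R^2$ forces $a^2\log(1/\varepsilon)\le C$. Finally we use droplets as barriers to transfer this bound to Dobrushin fields.

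### 2.3 Droplets

Fix a smooth, odd, nondecreasing function $\sigma_1$, equal to $1$ on $[1,\infty)$, with $\sigma_1'\ge\frac12$ on $[-\frac12,\frac12]$. Given
$$w\ge2,\qquad 0<\varepsilon\le1/w,$$
set $\sigma(z)=\sigma_1(z/w)$. For $R\ge2w$ define

$$k_R(x)=\varepsilon\sigma(R-|x|)-b(x),\qquad \mathcal F(R)=\log\big\langle e^{\phi(k_R+\varepsilon+b)}\big\rangle_{-\varepsilon-b}.$$

Here $b$ is either $0$, or a *wall* $H1_{\{|x|>3\ell\}}$ with $\ell\ge2w$. With a wall we only consider $R\in[\ell,2\ell]$. In both cases $b$ vanishes on $B_{R+w}$.

**Lemma 2.2.** *We have $|\mathcal F(R)|\le CR^2$. Moreover $m_{k_R}(x)=\mathsf m_R(R-|x|)$ for a nondecreasing function $\mathsf m_R$.*

*Proof.* The function $k_R+\varepsilon+b$ differs from $2\varepsilon1_{B_R}$ by at most $2\varepsilon$, on a shell of volume $O(wR^2)$. By (F2), replacing one by the other changes $\mathcal F$ by $O(\varepsilon wR^2)=O(R^2)$. The first claim now follows from (F1) and (F5), applied with $k=\varepsilon+b$.

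The magnetization is radial by (F1). The field $k_R$ is radially nonincreasing, so (F4a) applies to every half-space containing the origin. This gives the monotonicity. ∎

## 3 Capillary waves

### 3.1 The stiffness of a droplet

In Sections 3.1 and 3.2 we take $b=0$. Write $m$ and $G$ for the magnetization and covariance in the field $k_R$, and set
$$u(x)=\varepsilon\sigma'(R-|x|)\ge0,\qquad n(x)=x/|x| .$$
The quantity to be controlled is

$$\mathcal K(R)=G(u,u)-\sum_{i=1}^3G(n_iu,n_iu)=\frac12\iint|n(x)-n(x')|^2u(x)u(x')\,G(dx,dx').$$

**Proposition 3.1.** *There are a constant $\kappa>0$, independent of $\varepsilon$ and $w$, a sequence $R_j\to\infty$, and a bounded nondecreasing function $\mathsf m$ such that $\mathsf m_{R_j}\to\mathsf m$ almost everywhere and*

$$\mathcal K(R_j)\le8\pi\kappa,\qquad \frac{G(u,u)}{4\pi R_j^2}\longrightarrow\varepsilon a,\qquad\text{where }a=\int\sigma'\,d\mathsf m .$$

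*Proof.* Let $h_R=k_R+\varepsilon$, which is smooth and compactly supported. Differentiating in $R$ gives

$$\mathcal F'=\int um,\qquad \mathcal F''=\int(\partial_Ru)\,m+G(u,u).$$

By (F1), the function $y\mapsto\log\langle e^{\phi(h_R(\cdot-y))}\rangle_{-\varepsilon}$ is constant. We compute its Laplacian at $y=0$, using $\partial_ih_R=-n_iu$ and $\Delta h_R=\partial_Ru-2u/|x|$:

$$0=\int\Big(\partial_Ru-\frac{2u}{|x|}\Big)m+\sum_iG(n_iu,n_iu).\tag{3.1}$$

Subtract this from the expression for $\mathcal F''$. Since $\int u=O(\varepsilon R^2)$ and $\big||x|-R\big|\le w$ on the support of $u$, we obtain

$$\mathcal K(R)=\mathcal F''(R)-2\int\frac{um}{|x|}=\mathcal F''(R)-\frac2R\mathcal F'(R)+O(\varepsilon w).\tag{3.2}$$

Integrate (3.2) against $T^{-1}\vartheta(R/T)$, where $\vartheta$ is a fixed smooth probability density supported in $(1,2)$. After integration by parts, the bound $|\mathcal F|\le CR^2$ shows that the result is bounded, uniformly in $T\ge2w$, $\varepsilon$ and $w$. So $\mathcal K(R_j)\le8\pi\kappa$ along a sequence $R_j\to\infty$.

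By Helly's theorem we may assume that $\mathsf m_{R_j}\to\mathsf m$. Finally, (3.1) gives
$$G(u,u)=\mathcal K-\int\Big(\partial_Ru-\frac{2u}{|x|}\Big)m .$$
After division by $4\pi R_j^2$, the right side converges to $-\varepsilon\int\sigma''\mathsf m=\varepsilon a$. ∎

### 3.2 The planar limit

**Proposition 3.2.** *We have $a^2\log(1/\varepsilon)\le C$, uniformly in $w$.*

*Proof.* Assume that $a>0$.

*Step 1: the horizontal covariance.* Project the measure $\varepsilon^{-2}u(x)u(x')G(dx,dx')$ radially onto $S\times S$, where $S=\partial B_R$. The image is nonnegative and invariant under $O(3)$. It can therefore be written $dp\,\Gamma_p(dp')$, with $dp$ the area measure and $\Gamma_p$ equivariant. For every $p$,

$$\Gamma_p(S)=\frac{G(u,u)}{4\pi R^2\varepsilon^2},\qquad\int|p-p'|^2\,\Gamma_p(dp')=\frac{\mathcal K(R)}{2\pi\varepsilon^2}.$$

Take $p=R_je_3$ and project onto the tangent plane. The second moment bound gives tightness. Along a subsequence we obtain a rotation invariant measure $\Gamma$ on $\mathbb R^2$ with

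$$\Gamma(\mathbb R^2)=\frac a\varepsilon,\qquad\int|y|^2\,\Gamma(dy)\le\frac{4\kappa}{\varepsilon^2}.\tag{3.3}$$

For $g\in C_c(\mathbb R^2)$, lift $g$ to the sphere near $Re_3$, and put $g^R(x)=g(Rn(x))\,\sigma'(R-|x|)$. Rotations of the sphere converge locally to motions of the tangent plane, so

$$G(g^{R_j},\tilde g^{R_j})\longrightarrow\iint g(y)\,\tilde g(y+y')\,\Gamma(dy')\,dy.\tag{3.4}$$

*Step 2: reflection positivity.* The field $k_R$ is even in $x_1$. By (F4c), the right side of (3.4) is nonnegative when $g$ is supported in $\{y_1>0\}$ and $\tilde g$ is its mirror image.

Let $\gamma$ be the first marginal of $\Gamma$. Taking $g(y)=g_1(y_1)g_2(y_2/N)$ and letting $N\to\infty$, we see that the kernel $\gamma(s+t)$ is positive semidefinite on $(0,\infty)$. Since $\gamma$ is finite and even, the Bernstein–Widder theorem gives

$$\gamma(dt)=\int_{(0,\infty]}\frac\mu2e^{-\mu|t|}dt\;\varrho(d\mu)$$

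for a positive measure $\varrho$, where $\mu=\infty$ stands for a Dirac mass at $t=0$. By (3.3), $\varrho$ has mass $a/\varepsilon$ and $\int\mu^{-2}d\varrho\le\kappa/\varepsilon^2$. Rotation invariance and Jensen's inequality now yield

$$\widehat\Gamma(q)=\int\frac{\varrho(d\mu)}{1+|q|^2\mu^{-2}}\ge\frac{a^2}{\varepsilon a+\kappa|q|^2}.\tag{3.5}$$

*Step 3: the logarithm.* Fix $g\ge0$ with $|\hat g|\ge1$ on the unit disc. The function $g^R$ is bounded by $C/w$, and its support is covered by $Cw$ unit balls. Hence $G(g^R,g^R)\le C$ by (2.1). From (3.4) and (3.5),

$$C\ge\int_{|q|\le1}\frac{a^2\,dq}{\varepsilon a+\kappa|q|^2}=\frac{\pi a^2}\kappa\log\Big(1+\frac\kappa{\varepsilon a}\Big).$$

Since $a\le C$ by (F2), the proposition follows. ∎

### 3.3 Barriers

We now use droplets with a wall. Let $\theta$ be the reflection $x_3\mapsto-x_3$, and write $x=(x_\parallel,x_3)$.

**Lemma 3.3.** *Let $\ell\ge2w$. There is a field $\overline k$, with $\overline k\ge\varepsilon\sigma(x_3)$ everywhere and $\overline k\ge H$ outside $B_{5\ell}$, such that*

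$$m_{\overline k}(x)\le\frac{Cw}{\sqrt{\log(1/\varepsilon)}}+\frac C{\varepsilon\ell}\qquad\text{for a.e. $x$ with }|x_\parallel|\le1,\ 0\le x_3\le\frac w4-1 .$$

*Proof.* Take $b=H1_{\{|x|>3\ell\}}$. By Lemma 2.2 and the mean value theorem, there is $R\in[\ell,2\ell]$ with $\mathcal F'(R)\ge-C\ell$. Put $\underline m=\mathsf m_R$. Since
$$\mathcal F'(R)=4\pi\varepsilon\int\sigma'(z)\,\underline m(z)\,(R-z)^2dz$$
and $w\le1/\varepsilon$, we get

$$\int\sigma'\,\underline m\ge-\frac C{\varepsilon\ell}.\tag{3.6}$$

Define
$$\underline k(x)=k_R(x-Re_3),\qquad\overline k=-\underline k\circ\theta,\qquad\overline m(z)=-\underline m(-z).$$
We have $R-|x-Re_3|\le x_3$, so $\overline k$ satisfies the two required lower bounds. By (F1), its magnetization is $\overline m(|x+Re_3|-R)$, and $\overline m$ is nondecreasing. On the set in the statement, this is at most $\overline m(w/4)$.

The function $R'-|x-R'e_3|$ increases with $R'$. Hence, for $R'\ge R$, the field of the droplet without a wall centred at $R'e_3$ satisfies
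$$\underline k\le\varepsilon\sigma(R'-|x-R'e_3|)\le\varepsilon\sigma(x_3)\le\overline k .$$
Apply (F3) near the vertical axis and let $R'=R_j\to\infty$. This gives $\underline m\le\mathsf m\le\overline m$ almost everywhere on $[-w,w]$.

Recall that $\sigma'\ge1/(2w)$ on $[-w/2,w/2]$. Thus $\mathsf m(z)-\mathsf m(-z)\le2wa$ for $0<z<w/2$, and

$$2\overline m(w/4)\le\frac4w\int_{w/4}^{w/2}\big(\overline m(z)-\underline m(-z)\big)dz\le2wa+8\int\sigma'(\overline m-\underline m).$$

The last integral equals $-2\int\sigma'\underline m$. We conclude by (3.6) and Proposition 3.2. ∎

*Proof of Theorem 1.2.* By (F1) and (F4a), $m_h$ is odd in $x_3$ and nonnegative for $x_3>0$. Fix a point $x_0$ of the plane $\{x_3=0\}$ with $|x_0|\le L/2$, and an integer $z\ge1$. It suffices to prove that $m_h\le Cz/\sqrt{\log L}$ almost everywhere on
$$D=\{|x_\parallel-x_{0,\parallel}|\le1,\ 0\le x_3\le z\}.$$

Set
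$$w=4(z+2),\qquad\varepsilon=L^{-1/2},\qquad\ell=L/12 .$$
By (F2) we may assume that $L$ is large and that $w\le\sqrt{\log L}$. Then $\varepsilon w\le1$, $\ell\ge2w$, and $\varepsilon\sigma(\frac12)\ge\varepsilon/(4w)\ge1/L$.

Consider the odd field
$$h'=\operatorname{sgn}(x_3)\max\big(|h|,\ \varepsilon|\sigma(x_3)|1_{B_L}\big).$$
By (F4b), $m_h\le m_{h'}$ on $\{x_3>0\}$.

In $B_L$ we have $h'=\varepsilon\sigma(x_3)$ where $|x_3|\ge\frac12$, and $h'\le\varepsilon\sigma(\frac12)$ where $|x_3|\le\frac12$. So $h'\le\varepsilon\sigma(x_3+1)$ in $B_L$, while $h'\le H$ everywhere. The ball of radius $5\ell$ around $x_0-e_3$ lies in $B_L$. Therefore $h'\le\overline k(\cdot-x_0+e_3)$.

By (F3) and Lemma 3.3, almost everywhere on $D$,
$$m_h\le\frac{Cw}{\sqrt{\log L}}+\frac C{\sqrt L}.\qquad∎$$

*Proof of Corollary 1.4.* Limit points exist by (2.1). By (F4a) and (1.3), they are invariant under $\theta$. Since $h_n\circ\theta=-h_n$, property (F1) shows that reflecting by $\theta$ has the same effect on $\langle\cdot\rangle_{h_n}$ as replacing $\phi$ by $-\phi$. ∎

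## 4 Renormalization and construction of the states

### 4.1 The weakly coupled measure

Let $\nu^{\mathsf a,N}$ be the nearest-neighbour lattice $\Phi^4_3$ measure of mesh $\mathsf a$ on the torus of side $N$. It has coupling $\lambda$, mass parameter $M$, and the usual counterterms, chosen independently of $M$. We use the following known facts. Large $M$ is equivalent to small $\lambda$ by scaling [DHYZ, §1.2].

**Proposition 4.1.** *For every $\lambda>0$ and all large $M$, the following hold.*

1. *The variance of $\phi(f)$ under $\nu^{\mathsf a,N}$ is at most $C\|f\|_2^2$, uniformly in $\mathsf a$ and $N$* [BFS, BD].
2. *As $\mathsf a\to0$ and then $N\to\infty$, these measures converge to a measure $\nu$ that is even, Euclidean invariant and reflection positive* [HM, GH, DHYZ].
3. *The two-point function of $\nu$ satisfies $0\le S(x)\le Ce^{-c|x|}/|x|$* [FO, BFS, DHYZ].
4. *For $\psi\in C_c^\infty$ there is $\beta>0$ with $\int e^{\beta\phi(\psi)^4}d\nu<\infty$* [HS].

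### 4.2 Mollified mass terms

Let $\Lambda$ be a bounded open set and let $p_\delta$ be the heat kernel at time $\delta\le1$. Set

$$K(x,y)=1_\Lambda(x)\,p_\delta(x-y)\,1_\Lambda(y),\qquad Q=\iint K(x,y)\phi(x)\phi(y)\,dx\,dy .$$

For $v\ge0$ and $h\in\mathcal B$, let $Z_v(h)=\int e^{vQ/2+\phi(h)}d\nu$. Let $\langle\cdot\rangle_{v,h}$ be the corresponding state, with magnetization $m_{v,h}$ and covariance $G_{v,h}$.

**Lemma 4.2.** *The numbers $Z_v(h)$ are finite. The states $\langle\cdot\rangle_{v,h}$ are the limits, together with their moments, of their lattice versions.*

*Proof.* By Proposition 4.1(1)–(2), $Q$ and finitely many $\phi(f)$ converge jointly in law. So we only need uniform integrability.

Choose $\psi\in C_c^\infty$ with $\psi\ge0$ and $\psi\ge1$ on $\Lambda\cup\operatorname{supp}h$. By the first Griffiths inequality, it is enough to bound the lattice expectations of $e^{t\phi(\psi)^2}$ for every $t>0$.

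By the GHS inequality, $z^{-2}\log\int e^{z\phi(\psi)}d\nu^{\mathsf a,N}$ is nonincreasing in $z>0$. It converges to its continuum counterpart, which tends to $0$ as $z\to\infty$ by Proposition 4.1(4). Hence, for each $\eta>0$, the lattice Laplace transforms are eventually bounded by $C_\eta e^{\eta z^2}$ for all $z$. Integrating against a Gaussian density in $z$ gives the claim. ∎

The lattice versions are $\phi^4$ ferromagnets. The following inequalities therefore hold [SG].

- **(I1)** For $h\ge0$, moments with nonnegative test functions are nonnegative and increase with $h$, $v$ and $\Lambda$ (Griffiths).
- **(I2)** For every $h$, $0\le G_{v,h}\le G_{v,0}$. These are the FKG inequality and the inequality of Ding, Song and Sun [DSS], in the form given for $\phi^4$ in [BD, §2].
- **(I3)** If $|h'|\le h$, then $|m_{v,h'}|\le m_{v,h}$, $G_{v,h}\le G_{v,h'}$ and $Z_v(h')\le Z_v(h)$.
- **(I4)** Properties (F4a) and (F4b) hold when $\Lambda$ is symmetric under $\theta$.

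For (I3) and (I4), see the appendix. We will also use two consequences. Differentiating (I3) gives, for $h\ge0$, the GHS bound

$$\operatorname{Cov}_{v,h}(\phi(x),Q)\le2\,(G_{v,h}Km_{v,h})(x).\tag{4.1}$$

Let $U$ be minus the fourth cumulant at $h=0$. Expanding (I2) to second order in $h$ gives

$$U(f,g,h,h)\ge0\qquad\text{for }f,g\ge0\text{ and }h\text{ of arbitrary sign}.\tag{4.2}$$

The Lebowitz inequality also gives $U\ge0$ pointwise.

### 4.3 Bounds on the magnetization and the surface tension

The next proof trades the mass term for an external field. This is the mechanism of the mean field bounds in [Th, ABF].

**Proposition 4.3.** *Let $H,V\ge0$. There are constants $\bar m$ and $C$, independent of $\Lambda$ and $\delta$, such that $|m_{v,h}|\le\bar m$ for $v\le V$ and $|h|\le H$. Moreover, if $0\le h\le H$, $R\ge1$ and $\varsigma=1-2\cdot1_{B_R}$, then*

$$0\le\log Z_V(h)-\log Z_V(\varsigma h)\le CR^2 .$$

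*Proof. Step 1: sublinear growth at $v=0$.* Let $\mathfrak m(H)=\sup_{0\le h\le H}\|m_{0,h}\|_\infty$. Fix $\ell$ and $\psi\in C_c^\infty$ with $1_{B_\ell}\le\psi\le1$. For $x\in B_{\ell/2}$ and $0\le h\le H$, (I2) gives
$$m_{0,h}(x)\le m_{0,H\psi}(x)+H\int_{|y|\ge\ell/2}S .$$
By translation invariance, we may move any given point to an arbitrary position in $B_{\ell/2}$ and average over that position. Hence

$$\mathfrak m(H)\le C_\ell\int\psi\,m_{0,H\psi}+H\int_{|y|\ge\ell/2}S .$$

By convexity and Proposition 4.1(4),
$$\int\psi\,m_{0,H\psi}\le H^{-1}\log Z_0(2H\psi)=O(H^{1/3}).$$
So $\mathfrak m(H)=o(H)$ as $H\to\infty$. We can therefore choose $\bar m$ with $\mathfrak m(H+V\bar m)\le\bar m$.

*Step 2: the magnetization.* By (I1) and (I3) it suffices to treat $v=V$ and $h\ge0$. Put
$$h_v=h+(V-v)\,\bar m\,K1,\qquad m_v=m_{v,h_v}.$$
Since $K1\le1$, we have $m_0\le\bar m$. By (4.1),

$$\partial_vm_v\le G_{v,h_v}K(m_v-\bar m).$$

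For fixed $\Lambda$ and $\delta$, both $m_v$ and $G_{v,h_v}1_\Lambda$ are bounded functions, uniformly in $v\le V$. Indeed, Newman's inequality [Ne] states that
$$\int\phi(x)F\,d\nu\le\int S(x-y)\Big(\int\frac{\delta F}{\delta\phi(y)}d\nu\Big)dy$$
when $F$ has nonnegative Taylor kernels, and $K$ is a bounded kernel.

Gronwall's lemma, applied to $\|(m_v-\bar m)_+\|_\infty$, now shows that $m_v\le\bar m$ for all $v\le V$.

*Step 3: the surface tension.* Put
$$T(v)=\log Z_v(h_v)-\log Z_v(\varsigma h_v),\qquad\tilde m_v=\varsigma\,m_{v,\varsigma h_v}.$$
By (I3), $T\ge0$ and $|\tilde m_v|\le m_v\le\bar m$. The inequality $G_{v,h_v}\le G_{v,\varsigma h_v}$ gives

$$T'(v)\le\frac12\iint K(x,y)\big[m_v(x)m_v(y)-\varsigma(x)\varsigma(y)\tilde m_v(x)\tilde m_v(y)\big]-\bar m\int(K1)(m_v-\tilde m_v).$$

The bracket is at most
$$\bar m\,(m_v-\tilde m_v)(x)+\bar m\,(m_v-\tilde m_v)(y)+2\bar m^21_{\varsigma(x)\ne\varsigma(y)} .$$
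The first two terms cancel against the last integral. So $T'(v)\le\bar m^2\iint K1_{\varsigma(x)\ne\varsigma(y)}\le CR^2$.

It remains to bound $T(0)$. Let $h^{\rm in}$ and $h^{\rm out}$ be the parts of $h_0$ inside and outside $B_R$, and let $A(s,t)=\log Z_0(sh^{\rm out}+th^{\rm in})$. Since $A(-s,-t)=A(s,t)$, inequality (I2) gives

$$2T(0)=\iint_{[-1,1]^2}\partial_s\partial_tA\le4\iint h^{\rm out}(x)S(x-y)h^{\rm in}(y)\,dx\,dy\le CR^2 .$$

The last step uses Proposition 4.1(3). ∎

### 4.4 Renormalization of $\phi^2$

We now display the dependence on $\delta$, and write $\mathbb E$ for expectation under $\nu$.

**Proposition 4.4.** *As $\delta\to0$, $Q_\delta-\mathbb EQ_\delta$ converges in $L^2(\nu)$ to a limit $\int_\Lambda{:}\phi^2{:}$. For every $v\ge0$, the exponentials $e^{v(Q_\delta-\mathbb EQ_\delta)/2}$ converge in every $L^p(\nu)$ with $p<\infty$. The limit is additive when $\Lambda$ is cut by a plane.*

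*Proof. Convergence.* We have

$$\operatorname{Cov}(Q_\delta,Q_{\delta'})=2\operatorname{Tr}(K_\delta SK_{\delta'}S)-U(K_\delta,K_{\delta'}).$$

The trace converges as $\delta,\delta'\to0$, because $S$ is Hilbert–Schmidt on $L^2(\Lambda)$ and $K_\delta\to1$ strongly there.

By (I1), the second term is at most the first. The operators $K_\delta$ have nonnegative kernels, and they increase as quadratic forms when $\delta$ decreases. By (4.2), $U(K_\delta,K_{\delta'})$ therefore increases when either parameter decreases. So the covariance has a limit, and $Q_\delta-\mathbb EQ_\delta$ is Cauchy in $L^2$.

*Exponential moments.* Write $G_v=G_{v,0}$. By (I1) and Proposition 4.3,

$$G_v1_\Lambda(x)\le\langle\phi(x)\sinh\phi(1_\Lambda)\rangle_{v,0}=m_{v,1_\Lambda}(x)\,\langle e^{\phi(1_\Lambda)}\rangle_{v,0}\le\bar m\,e^{\bar m|\Lambda|}.$$

By Schur's test, $G_v$ is bounded on $L^2(\Lambda)$, uniformly in $\delta$ and locally uniformly in $v$.

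The Lebowitz inequality gives $0\le\partial_vG_v\le G_vK_\delta G_v$ as kernels. By Gronwall's lemma, the Hilbert–Schmidt norm of $G_v$ on $L^2(\Lambda)$ is bounded in the same way. Hence so is

$$\partial_v^2\log Z_v(0)=\tfrac14\operatorname{Var}_{v,0}(Q_\delta)\le\tfrac12\|G_v\|_{\rm HS}^2 .$$

This bounds $\mathbb Ee^{v(Q_\delta-\mathbb EQ_\delta)/2}$ for every $v$, uniformly in $\delta$. The convergence of the exponentials follows.

*Additivity.* Let $K'_\delta$ be the part of $K_\delta$ that couples the two sides of the plane. By the Lebowitz inequality, the variance of the corresponding quadratic form is at most $2\|S\|_2^2\|K_\delta'1\|_2^2$. This tends to $0$. ∎

### 4.5 The infinite volume limit

*Proof of Theorem 1.3.* Take $v=V=M-r$ and let $\delta\to0$. By Proposition 4.4 we obtain the finite volume states in (1.2). They inherit (I1)–(I4) and Proposition 4.3.

They also satisfy (F4c) when $\Lambda$ is symmetric. Indeed $\nu$ is reflection positive, and by additivity their density is the product of a function of the field in $\mathbb H$ and of its reflection.

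Let $k=c\ge0$ be constant. By (I1), the moments increase with $\Lambda$. By Proposition 4.3 they obey the bound (2.1), uniformly in $\Lambda$. So the limit exists, together with its exponential moments, and does not depend on the exhaustion of $\mathbb R^3$. Since $\nu$ is Euclidean invariant and $p_\delta$ is radial, the limit is Euclidean invariant.

The case $c<0$ follows by changing the sign of $\phi$. The case $k=c+h$ follows by multiplying by $e^{\phi(h)}$ and normalizing. This proves the existence of (1.2) and property (F1).

Properties (F2) and (F5) follow from Proposition 4.3, and (F3) follows from (I2). Property (F4) follows by using an exhaustion symmetric under $\theta$. ∎

## Appendix A: A duplication lemma

We derive (I3) and (I4) on the lattice. The method is that of Lebowitz [Le] and of Ellis and Monroe [EM]. Its use for reflections goes back to [vB, MMS].

Consider finitely many real variables $s_x,d_x$, with density proportional to

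$$\exp\Big(\sum J^s_{xy}s_xs_y+\sum J^d_{xy}d_xd_y+\sum(h^s_xs_x+h^d_xd_x)-\sum P_x\Big).$$

Here $J^s,J^d\ge0$, and $P_x=g(s_x^4+6s_x^2d_x^2+d_x^4)+a_xs_x^2+b_xd_x^2$ with $g>0$. We also allow sites that carry only a variable $s_x$, with an even quartic potential.

**Lemma A.1.**

1. *If $h^d\ge0$, there is a coupling of $(s,d)$ with a pair $(s,d')$ distributed as $(s,-d)$, such that $d'\le d$. In particular $\langle d_x\rangle\ge0$.*
2. *If $h^s,h^d\ge0$, then $\operatorname{Cov}(d_x,d_y)\ge0$ and $\operatorname{Cov}(s_x,d_y)\le0$.*

*Proof.* Conditionally on $s$, the variables $d$ and $-d$ are the same ferromagnet in the fields $h^d$ and $-h^d$. The FKG inequality gives the first claim.

For the second, take an independent copy $(\tilde s,\tilde d)$, and set
$$\alpha=\frac{s+\tilde s}{\sqrt2},\qquad\beta=\frac{s-\tilde s}{\sqrt2},\qquad\gamma=\frac{\tilde d+d}{\sqrt2},\qquad\omega=\frac{\tilde d-d}{\sqrt2}.$$
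The pair interactions remain ferromagnetic, and the fields on $\alpha$ and $\gamma$ are nonnegative. We have

$$s^2d^2+\tilde s^2\tilde d^2=\tfrac12(\alpha^2+\beta^2)(\gamma^2+\omega^2)-2\alpha\beta\gamma\omega .$$

So the single-site weight is $e^{12g\alpha\beta\gamma\omega}$ times a function that is even in each variable. Expanding the exponentials shows that every monomial in $\alpha,\beta,\gamma,\omega$ has nonnegative expectation. Finally,
$$\langle\omega_x\omega_y\rangle=\operatorname{Cov}(d_x,d_y),\qquad\langle\beta_x\omega_y\rangle=-\operatorname{Cov}(s_x,d_y).\qquad∎$$

For (I3), let $s,d=(\phi\pm\phi')/\sqrt2$, where $\phi,\phi'$ are independent and have fields $h,h'$. Both $h^s$ and $h^d$ are nonnegative. Part 1, applied to $d$ and to $s$, gives $|m_{h'}|\le m_h$. Part 2 gives $G_h\le G_{h'}$. The inequality $Z_v(h')\le Z_v(h)$ follows by expanding in the field.

For (I4), the Euclidean invariance of $\nu$ allows us to assume that $\theta$ is the reflection in a coordinate plane of sites. On one half of the torus, set $s_x,d_x=(\phi_x\pm\phi_{\theta x})/\sqrt2$. The new couplings are $J_{xy}\pm J_{x,\theta y}$, and they are nonnegative because $p_\delta$ is radially decreasing.

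Part 1 gives (F4a), since $(s,-d)$ represents the reflected field. If the external field is odd then $h^s=0$. Part 2 then shows that $\langle d_x\rangle$ increases with $h^d$, which is (F4b).

## References

- [ABF] M. Aizenman, D. Barsky, R. Fernández, *J. Stat. Phys.* 47 (1987).
- [Ai] M. Aizenman, *Comm. Math. Phys.* 73 (1980).
- [BD] R. Bauerschmidt, B. Dagallier, Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures, arXiv:2202.02295.
- [BDW] R. Bauerschmidt, B. Dagallier, H. Weber, Holley–Stroock uniqueness method for the $\varphi^4_2$ dynamics, arXiv:2504.08606.
- [BEF] J. Bricmont, A. El Mellouki, J. Fröhlich, *J. Stat. Phys.* 42 (1986).
- [BFS] D. Brydges, J. Fröhlich, A. Sokal, *Comm. Math. Phys.* 91 (1983).
- [BLL] H. Brascamp, E. Lieb, J. Lebowitz, *Bull. Inst. Internat. Statist.* 46 (1975).
- [BLS] F. Buff, R. Lovett, F. Stillinger, *Phys. Rev. Lett.* 15 (1965).
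- [CC] R. Catellier, K. Chouk, Paracontrolled distributions and the 3-dimensional stochastic quantization equation, *Ann. Probab.* 46 (2018).
- [CGW] A. Chandra, T. Gunaratnam, H. Weber, Phase transitions for $\phi^4_3$, *Comm. Math. Phys.* 392 (2022).
- [DHYZ] P. Duch, M. Hairer, J. Yi, W. Zhao, Ergodicity of infinite volume $\Phi^4_3$ at high temperature, arXiv:2508.07776.
- [Do] R. Dobrushin, *Theory Probab. Appl.* 17 (1972).
- [DSS] J. Ding, J. Song, R. Sun, A new correlation inequality for Ising models with external fields, arXiv:2107.09243.
- [EM] R. Ellis, J. Monroe, *Comm. Math. Phys.* 41 (1975).
- [FO] J. Feldman, K. Osterwalder, *Ann. Physics* 97 (1976); and The construction of $\lambda\phi^4_3$ quantum field models, Colloq. Internat. CNRS (1976).
- [FS] J. Fröhlich, T. Spencer, *Comm. Math. Phys.* 81 (1981).
- [FSS] J. Fröhlich, B. Simon, T. Spencer, *Comm. Math. Phys.* 50 (1976).
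- [GH] M. Gubinelli, M. Hofmanová, A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory, *Comm. Math. Phys.* 384 (2021).
- [Ha] M. Hairer, A theory of regularity structures, *Invent. Math.* 198 (2014).
- [Hi] Y. Higuchi, in *Random Fields (Esztergom, 1979)*, North-Holland (1981).
- [HM] M. Hairer, K. Matetski, Discretisations of rough stochastic PDEs, *Ann. Probab.* 46 (2018).
- [HS] M. Hairer, R. Steele, The $\Phi^4_3$ measure has sub-Gaussian tails, *J. Stat. Phys.* 186 (2022).
- [JR] D. Jasnow, J. Rudnick, *Phys. Rev. Lett.* 41 (1978).
- [Le] J. Lebowitz, *Comm. Math. Phys.* 35 (1974).
- [LMB] R. Lovett, C. Mou, F. Buff, *J. Chem. Phys.* 65 (1976).
- [MMS] A. Messager, S. Miracle-Solé, *J. Stat. Phys.* 17 (1977).
- [MW] J.-C. Mourrat, H. Weber, *Comm. Math. Phys.* 356 (2017).
- [Ne] C. Newman, Gaussian correlation inequalities for ferromagnets, *Z. Wahrsch. Verw. Gebiete* 33 (1975).
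- [SG] B. Simon, R. Griffiths, *Comm. Math. Phys.* 33 (1973).
- [Th] C. Thompson, *Comm. Math. Phys.* 24 (1971).
- [TZ] D. Triezenberg, R. Zwanzig, *Phys. Rev. Lett.* 28 (1972).
- [vB] H. van Beijeren, *Comm. Math. Phys.* 40 (1975).
- [We] M. Wertheim, *J. Chem. Phys.* 65 (1976).
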